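\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\A}{{\mathbb L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Ext}{{\mathcal E}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Image}{\operatorname{Image}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Hodge Laplacians with discrete spectrum and a Weyl law on Brownian loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

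Let $M$ be a closed connected Riemannian manifold of dimension $n\ge1$, let $p_t$ be the heat kernel of its Brownian motion, and fix $T>0$. We write $\LL$ for either the \emph{free} loop space of continuous maps $\sigma:\R/T{\mathbb Z}\to M$, or a \emph{pinned} space of continuous maps $\sigma:[0,T]\to M$ with both end points prescribed. The based loop space is of the second kind. In each case $\LL$ carries the Brownian probability measure $\mu$, whose finite dimensional distributions are proportional to products of heat kernels. Complete the tangent space at $\sigma$ in the norm
$$|v|^2=\int_0^T|v_t|^2\,dt$$
to get a Hilbert space $T_\sigma$. Let $\Omega^q$ be the space of $L^2(\mu)$ sections of the Hilbert exterior powers $\wedge^qT_\sigma$, vectors and covectors being identified. A \emph{cylindrical function} is a smooth function of finitely many integrals $\int_0^Tg(t,\sigma_t)dt$ with $g$ smooth. A \emph{cylindrical form} is a finite sum of terms $F_0\,dF_1\wedge\dots\wedge dF_q$ with the $F_j$ cylindrical. These forms are dense in $\Omega^q$ and are preserved by the usual exterior derivative $d$.

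\bigskip

The search for a Hodge theory on such spaces goes back to Gross \cite{Gross}. It has mostly been pursued with tangent vectors of finite energy, those of the Bismut tangent spaces. These are not closed under Lie brackets, so that even the definition of $d$ is a problem. Elworthy and Li \cite{EL1,EL2} solved it for one forms on based path spaces, using It\^o maps and a deformation of the second exterior power by curvature. Elworthy and Yang \cite{EY} proved that the resulting first cohomology vanishes. Shigekawa \cite{Shigekawa} had treated flat Wiener space, and Fang and Franchi \cite{FF} had constructed a complex on loop groups. For compact simply connected groups Aida \cite{Aida} showed that it has no harmonic one forms. On submanifolds of Wiener space modelling loop spaces, Kusuoka \cite{Kusuoka} announced a map from harmonic forms onto real cohomology, injective in degrees $0$ and $1$. L\'eandre \cite{Leandre} has de Rham theories which are not of $L^2$ type. Degree zero is already delicate: Eberle \cite{Eberle1} found simply connected $M$ whose loop spaces have no spectral gap, and a logarithmic Sobolev inequality for loops on round spheres has appeared only recently \cite{LinWu}. With finite energy tangent vectors the Laplacian does not have compact resolvent even on Wiener space, so there are no eigenvalues to count.

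\bigskip

We use instead the $L^2$ metric above, as in Witten's heuristic treatment of loop space \cite{Witten}. On functions it gives the Dirichlet form of R\"ockner, Wu, Zhu and Zhu \cite{RWZZ}, introduced for the stochastic heat equation with values in $M$; see also \cite{BGHZ}. For every $M$ we show that $d$ is closable in all degrees, with no deformation of the exterior powers (Theorem \ref{th:closable}). So there are self-adjoint Laplacians $\Delta^q=\bar d\,d^*+d^*\bar d$ on $\Omega^q$. Our main results hold under the condition

\medskip
\noindent{\bf (C)}\quad {\it every complete geodesic of $M$ contains a pair of conjugate points.}
\medskip

\noindent By Myers' theorem this covers all manifolds of positive Ricci curvature. Under (C), for free and pinned spaces, for every $T$ and in every degree $q$, we prove that $\Delta^q$ \emph{has compact resolvent} (Theorem \ref{th:compact}), that
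$$\Ker\Delta^q\cong H^q(\LL;\R)$$
(Theorem \ref{th:hodge}), and that the number $\N_q(E)$ of its eigenvalues in $[0,E]$ obeys the Weyl law
$$\log\N_q(E)=E^{1/3+o(1)},\qquad E\to\infty$$
(Theorem \ref{th:weyl}). In particular $e^{-t\Delta^q}$ is of trace class. Each eigenvalue is also the limit of the corresponding eigenvalues of Witten Laplacians on spaces of geodesic polygons (Theorem \ref{th:limit}). As far as we know the discreteness of the spectrum is new even for functions on the loop space of a sphere. We make no claim about the complexes built on Bismut tangent spaces, nor that (C) is necessary.

\bigskip

From \cite{EL1} we take the idea of pulling forms back by a well behaved random map and averaging out the noise. Our map is a version of L\'evy's midpoint construction, and it gives a chain map from forms on $\LL$ to forms on a space of polygons. Condition (C) makes fast polygons very unstable, which yields a Hardy inequality strong enough to absorb the negative part of the Weitzenb\"ock formula. To return from polygons to loops we average over shifted partitions of the time interval. Polygonal approximation is classical \cite{Milnor}, and is used for Wiener measure in \cite{AD}. Bisection is used for local Poincar\'e inequalities in \cite{Eberle2}. For weighted Hodge theory and compactness criteria in finite dimensions see \cite{AS,HN}.

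\section{Filling in polygons; closability of $d$}\label{se:fill}

{\bf A.} By scaling the metric we can assume $T\le1$. Embed $M$ isometrically in $\R^m$. Let $P_x$ be the orthogonal projection onto $T_xM$ and $\delta$ the Riemannian distance. Put $H=L^2([0,T];\R^m)$ and $\A^q=L^2(\mu;\wedge^qH)$. Then $\Omega^q=\Pi\A^q$, where $\Pi$ is pointwise projection onto $\wedge^qT_\sigma$.

Fix a bound $q_0$ for the degrees considered, and a small $\theta>0$. In exponents $O(\theta)$ means a quantity bounded by an absolute multiple of $\theta$. Let $N$ be a large power of $2$ and put
$$\eta=T/N,\qquad r=r_N\in[N^{-\theta},\,1.1N^{-\theta}].$$
By Sard's theorem we can choose $r$ so that $Nr$ is not the length of a geodesic belonging to $\LL$. We write $a\lesssim b$ for $a\le Cb$. Unless otherwise stated the constants, and how large $N$ must be, depend only on $M\subset\R^m$, $q_0$ and $\theta$. \emph{They do not depend on $T$ or on the end points.} Since $r\ge\eta^\theta$ we have $\eta^{3/8}\ll r$ and $\eta^{-1/2}r^{-1}\le r\eta^{-1}$.

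We use the following known facts, for which see \cite[Theorem 1.1]{Ludewig} and \cite[Chapter 5]{Hsu}. On a fixed neighbourhood of the diagonal and for $0<t\le1$,
\begin{equation}\label{heat}
p_t(x,y)=(2\pi t)^{-n/2}e^{-\delta(x,y)^2/2t}a(t,x,y),
\end{equation}
where $\log a$ and its space derivatives of each order are bounded, and its first derivatives are $O(\delta(x,y)+t)$. Outside any fixed neighbourhood of the diagonal $p_t\le Ce^{-c/t}$.

\bigskip

{\bf B.} Let $\T$ be a partition of the time interval, or circle, into intervals with lengths in $[\eta,2\eta]$. Let $\PP^\T$ be the set of configurations $y=(\sigma_t)_{t\in\T}$, $\sigma\in\LL$, whose increments are less than $3r$. Here an increment is the distance between consecutive points.

\begin{lemma}\label{le:fill}
There is a random $C^1$ map $\Phi^\T:\PP^\T\to\LL$, with $\Phi^\T(y)$ passing through $y$, such that:
\begin{enumerate}
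\item[(i)] $\Phi^\T(y)$ is uniformly within $C\eta^{3/8}$ of the geodesic polygon through $y$;
\item[(ii)] on the $j$-th interval of $\T$, the derivative $D\Phi^\T(u)$ differs from the linear interpolation of $u$ in $\R^m$ by at most $Cr(|u_j|+|u_{j+1}|)$;
\item[(iii)] the law of $\Phi^\T(y)$ has a density $Z$ with respect to $\mu(\,\cdot\,|y)$, and $\E\{(Z-1)^2|y\}\lesssim r^2$.
\end{enumerate}
\end{lemma}

{\it Proof.} For points $x,x'$ at a small distance $\delta$, with midpoint $c$, set
$$G(w)=\delta(x,\exp_cw)^2+\delta(\exp_cw,x')^2,\qquad A=\Hess G(0).$$
When $x=x'$ we have $G(w)=2|w|^2$. So by smoothness $G(w)=G(0)+\frac12\la Aw,w\ra+O(\delta|w|^3)$. Define $\Psi(x,x',\zeta)=\exp_c(A^{-1/2}P_c\zeta)$. Given the values $x,x'$ at the ends of an interval of length $t$, assign to its middle the value $\Psi(x,x',\sqrt t\,\omega)$. Here $\omega$ is a standard Gaussian vector in $\R^m$ conditioned on $|\omega|\le t^{-1/8}$. Start from $y$ and iterate, with independent $\omega$'s.

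Each new point is within $Ct^{3/8}$ of the geodesic midpoint. So after $k$ steps the increments are $\lesssim2^{-3k/8}r$. Moreover
$$D_{x,x'}\Psi(u,u')=\tfrac12(u+u')+O\big((\delta+|\zeta|)(|u|+|u'|)\big).$$
These errors are summable in $k$, with sum $O(r)$. The piecewise linear interpolations therefore converge uniformly together with their derivatives in $y$, and the limit satisfies (i) and (ii).

Under $\mu$ the middle point has law $p_{t/2}(x,z)p_{t/2}(z,x')dz/p_t(x,x')$. Write $z=\exp_c(\sqrt tA^{-1/2}\xi)$. By the facts in \S\ref{se:fill}A this law gives mass $1-O(t^2)$ to $D=\{|\xi|\le t^{-1/8}\}$. On $D$ it is proportional to $e^h\gamma$, where $\gamma$ is the standard Gaussian measure and
$$|h|\lesssim(\delta\sqrt t+t)(1+|\xi|^3)\lesssim1.$$
The law used in our construction is at most $(1+Ct^2)1_D\gamma$. The second moment of its density with respect to the true law is thus at most
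$$(1+Ct^2)\int_De^hd\gamma\int_De^{-h}d\gamma\le1+C(\delta^2t+t^2).$$
For both laws the points added at one step are conditionally independent. The sum of $\delta^2t+t^2$ over the intervals of step $k$ is $\lesssim2^{-3k/4}r^2$. So the densities after $k$ steps form a martingale with second moments at most $1+Cr^2$, which gives (iii). \hfill Q.E.D.

\bigskip

Since $Z$ vanishes on the paths which violate (i), we deduce
\begin{equation}\label{close}
\mu\big(\sigma\hbox{ is not within $C\eta^{3/8}$ of the polygon through }y\ \big|\ y\big)\lesssim r^2.
\end{equation}

\bigskip

{\bf C.} Now take the uniform partition, and write $\Phi$ for its map. Put $x_i=\sigma(i\eta)$, $\delta_i=\delta(x_i,x_{i+1})$, $\delta_*=\max_i\delta_i$ and
$$\PP_N=\{x:\delta_*<r\}.$$
Let $H_N\subset H$ consist of the step functions $u$, equal to $u_i$ on $[i\eta,(i+1)\eta)$. Indices are taken modulo $N$ in the free case, and $u_0=u_N=0$ in the pinned case. We regard $T_x\PP_N$ as a subspace of $H_N$, and write $\Pi_x$ for the projections onto its exterior powers. The gradient for the induced metric satisfies $|\nabla f|^2=\eta^{-1}\sum|\nabla_if|^2$, where $\nabla_i$ is the gradient of $M$ in the variable $x_i$.

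Fix a smooth $W:[0,1)\to[0,\infty)$, zero on $[0,\frac12]$, with $W'(s)/s$ non-decreasing and $W'(s)=(1-s)^{-1/\theta}$ near $1$. Set
$$U(\delta)=\frac{\delta^2}{2\eta}+\frac{r^2}\eta W(\delta/r),\qquad
\kappa^2=\exp\Big(-\frac{r^2}\eta\sum_iW(\delta_i/r)\Big),$$
with $\kappa=0$ off $\PP_N$. Let $\mu_N$ be $\kappa^2$ times the law of $x$. It is proportional to $e^{-V}dx$, where
$$V=\sum_i\big(U(\delta_i)-\log a(\eta,x_i,x_{i+1})\big).$$
Let $\Omega^q_N$ be the $L^2(\mu_N)$ forms on $\PP_N$, with $d$ taken on its maximal domain. The map $\iota w=\kappa w$ embeds $\Omega_N^q$ isometrically in $\A^q$. Define $R=R_N:\A^q\to\Omega^q_N$ by
$$R\phi=\E\,\Phi^*\phi.$$
Note that $R=R\,\Pi$. Let $J:H_N\to H$ be linear interpolation of the values $u_i$; it is a contraction. Parts (ii) and (iii) of Lemma \ref{le:fill} and the Cauchy-Schwarz inequality give
\begin{equation}\label{R}
\|R\|\le1+Cr,\qquad\|R^*w-\kappa^2(\wedge^qJ)w\|\lesssim r\|w\|.
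\end{equation}

Throughout, $\chi$ is a cut-off function of $\delta_*/r$, equal to $1$ for $\delta_*\le r/16$ and to $0$ for $\delta_*\ge r/8$. It satisfies $|\nabla\chi|\lesssim\eta^{-1/2}r^{-1}$.

\begin{theorem}\label{th:closable}
For every closed $M$ and every $q$, the exterior derivative on cylindrical forms is closable from $\Omega^q$ to $\Omega^{q+1}$. Its closure satisfies $\bar d\,\bar d=0$ and $R\,\bar d\subset d\,R$.
\end{theorem}

{\it Proof.} Since $\Phi$ is $C^1$ with bounded derivative, $dR\phi=R\,d\phi$ in the sense of distributions for cylindrical $\phi$. Suppose $\phi_k\to0$ and $d\phi_k\to\psi$. Then $R_N\psi=0$ for all large $N$.

Let $F$ be a smooth function of $\sigma$ at finitely many dyadic multiples of $T$, and let $h_1,\dots,h_p\in C_c^\infty((0,T);\R^m)$. With $h^N_j\in H_N$ the step function with values $h_j(i\eta)$, put
\begin{equation}\label{test}
e=F\,\Pi(h_1\wedge\dots\wedge h_p),\qquad e_N=\chi F\,\Pi_x(h^N_1\wedge\dots\wedge h^N_p).
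\end{equation}
The forms $e$ are total in $\Omega^p$. By H\"older continuity of the paths, bounded convergence and (\ref{R}), both $\iota e_N$ and $R_N^*e_N$ tend to $e$. Taking $p=q+1$ gives $\psi=0$. The other statements follow by closure. \hfill Q.E.D.

\bigskip

We now have Hilbert complexes $\Omega^\cdot$ and $\Omega_N^\cdot$ in the sense of \cite{BL}. The closed, densely defined form $Q(\phi)=\|\bar d\phi\|^2+\|d^*\phi\|^2$ determines $\Delta^q$. In the same way we have $Q_N$ and $\Delta^q_N$. The spectral projections of the Laplacians commute with the differentials and their adjoints.

\section{Conjugate points and forms on spaces of polygons}\label{se:polygons}

{\bf A.} From now on assume (C). By compactness of the unit tangent bundle there are $\ell,c>0$ such that every geodesic of length $\ell$ carries a normal field $Y$, vanishing at the ends, with $|Y|\le1$ and index form $I(Y,Y)\le-c$.

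Call $\tau_i=U'(\delta_i)$ the \emph{tension} of the $i$-th edge. Put $\tau_*=\max_i\tau_i$ and
$$B=\{\delta_*\ge r/16\}=\{\tau_*\ge r/(16\eta)\}.$$

\begin{proposition}\label{pr:hardy}
For Lipschitz $f$ with compact support in $\PP_N$,
$$\eta^{-1}r^{-3}\int_B\tau_*f^2\,d\mu_N\lesssim\|\nabla f\|^2+r^2\eta^{-2}\|f\|^2.$$
\end{proposition}

{\it Proof.} Divide the edges into runs of $K_0$ consecutive edges, where $K_0$ is a power of $2$ in $[r^{-5},2r^{-5})$. Fix a run $A$ and freeze all the $x_i$ except those interior to $A$. On these variables use the ordinary product metric, with gradient $\nabla_A$, and integrate against $e^{-V}$. Let $\tau_A$ be the largest tension in $A$. For $\Theta=2^kr/(16\eta)$, $k\ge0$, let
$$\mathcal O=\{\Theta/4<\tau_A<4\Theta\}.$$
We have $r^{-1}\lesssim\Theta^{2\theta}$. So, by the choice of $W$, the derivatives of $V$ of orders one to three are $\lesssim\Theta^{1+O(\theta)}$ on $\{\tau_A\le8\Theta\}$, as are the first derivatives of the tensions.

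\medskip
\emph{Step 1: at a point of $\mathcal O$ where $|\nabla_AV|\le\Theta^{3/4}$, the Hessian of $V$ has at least $cr^{-4}$ eigenvalues below $-c\Theta r$.}

At an interior vertex $\nabla_iV=\tau_{i-1}e_i^--\tau_ie_i^++O(1)$, where $e_i^\mp$ are the unit tangents of the incoming and outgoing edges. So the tensions in $A$ agree to within $C\Theta^{3/4+O(\theta)}$, and the corners have angles $\lesssim\Theta^{-1/4}$. Since $U''(\delta)\ge U'(\delta)/\delta$, the edge lengths agree to within $C\Theta^{-1/4+O(\theta)}$. They are all $\gtrsim r$.

Thus $A$ contains $\gtrsim r^{-4}$ non-overlapping sub-runs of total length between $\ell+1$ and $\ell+2$, each with $\lesssim r^{-1}$ edges. Having bounded length, each sub-run is within $C\Theta^{-1/4+O(\theta)}$ of a configuration equally spaced along a geodesic, with a common tension $\tau\gtrsim\Theta$. Let $u$ consist of the values at the vertices of a field $Y$ as above along this geodesic, extended by zero. Then $|u|^2\lesssim r^{-1}$. The first variation of each edge length vanishes, and Jacobi fields minimise the index form on short segments. So at the geodesic configuration
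\begin{equation}\label{index}
\Hess\Big(\sum U(\delta_i)\Big)(u,u)\le\tau I(Y,Y)\le-c\Theta.
\end{equation}
Moving back to the actual configuration, and including the terms $\log a$, changes this by at most $C\Theta^{3/4+O(\theta)}$. The vectors $u$ belonging to different sub-runs are orthogonal for both the metric and the Hessian. This proves Step 1.

\medskip
\emph{Step 2: if $f$ has compact support in $\mathcal O$ then}
\begin{equation}\label{local}
\Theta r^{-3}\|f\|^2\lesssim\|\nabla_Af\|^2.
\end{equation}
For any vector field $X$, integration by parts gives
$$\int f^2\big(\la X,\nabla_AV\ra-\operatorname{div}X\big)=2\int f\la\nabla_Af,X\ra.$$
Taking $X=\nabla_AV$ yields
\begin{equation}\label{gradV}
\|f\,\nabla_AV\|\lesssim\|\nabla_Af\|+\Theta^{1/2+O(\theta)}\|f\|.
\end{equation}
Next let $\beta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Define the matrix field $\Gamma=\beta(\Hess V/(\Theta r^2))$. Then $0\le\Gamma\le1$ and $|\operatorname{div}\Gamma|\lesssim\Theta^{O(\theta)}$. Taking $X=\Gamma\nabla_AV$ yields
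$$\|\nabla_Af\|^2\ge\int f^2\big(-\tr(\Gamma\Hess V)-\la\operatorname{div}\Gamma,\nabla_AV\ra\big).$$
The term $-\tr(\Gamma\Hess V)$ is never negative, and by Step 1 it is $\gtrsim\Theta r^{-3}$ where $|\nabla_AV|\le\Theta^{3/4}$. So everywhere on $\mathcal O$ the bracket is at least $c\Theta r^{-3}-C\Theta^{1/4+O(\theta)}|\nabla_AV|$. With (\ref{gradV}) we get
$$\Theta r^{-3}\|f\|^2\lesssim\|\nabla_Af\|^2+\Theta^{3/4+O(\theta)}\|f\|^2,$$
and (\ref{local}) follows.

\medskip
\emph{Step 3.} Let $\zeta$ be a cut-off function of $\tau_A/\Theta$, equal to $1$ on $[1,2]$ and supported in $[\frac12,3]$. Then $|\nabla_A\zeta|\lesssim\Theta^{O(\theta)}$. Apply (\ref{local}) to $\zeta^2f$ and use $\zeta^2|\nabla_A\zeta|^2\le\Theta\zeta^4+C\Theta^{-1+O(\theta)}$. This gives
$$\Theta r^{-3}\int\zeta^4f^2\lesssim\int\zeta^4|\nabla_Af|^2+\Theta^{-1+O(\theta)}\int f^2.$$
Integrate over the frozen variables, sum over $\Theta$ and over the runs, and multiply by $\eta^{-1}$. There are at most $\eta^{-1}$ runs, and their interior vertices are disjoint. The coefficients of the last terms add up to at most $C\eta^{-1-O(\theta)}\lesssim r^2\eta^{-2}$. \hfill Q.E.D.

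\bigskip

{\bf B.} For $u\in H_N$ put $|\partial u|^2=\eta^{-1}\sum|u_{i+1}-u_i|^2$. For $e\in\wedge^qH_N$ put $|\partial e|^2=\la d\Lambda(\partial^*\partial)e,e\ra$, where $d\Lambda$ extends an operator to the exterior algebra as a derivation. If $A:H_N\to H$ satisfies $\|A\|\le2$ and $|Au-u|\lesssim\eta|\partial u|$, then by changing one tensor factor at a time
\begin{equation}\label{factor}
|(\wedge^qA)e-e|\lesssim\eta|\partial e|.
\end{equation}
For a form $w$, and for any $g:\PP_N\to\wedge^qH_N$, define
$$[w]=\eta\,Q_N(w)^{1/2}+r\|w\|,\qquad[g]_*=\eta\|\nabla g\|+\eta\|\partial g\|+r\|g\|.$$
Here, and always, $\nabla g$ is the componentwise gradient.

\begin{proposition}\label{pr:garding}
For $w\in\Dom Q_N$,
\begin{equation}\label{garding}
[w]_*+r^{-1}\|1_Bw\|+\|R^*w-\iota w\|\lesssim[w].
\end{equation}
If $g$ vanishes where $\delta_*\ge r/2$, then
\begin{equation}\label{converse}
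[\Pi_xg]\lesssim[g]_*.
\end{equation}
Each $\Delta^q_N$ has compact resolvent.
\end{proposition}

{\it Proof.} For compactly supported $H^1$ forms the weighted Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
Q_N(w,w')=\la\Pi_x\nabla w,\Pi_x\nabla w'\ra+\la(d\Lambda(\Hess V)+{\mathcal R})w,w'\ra.
\end{equation}
Decompose $\wedge^qH_N$ orthogonally according to the number of factors at each vertex. The summands are preserved by $\Pi_x$ and by the curvature term ${\mathcal R}$, and each involves at most $q$ vertices. Hence
\begin{equation}\label{curv}
|{\mathcal R}e|\lesssim\eta^{-1}|e|,\qquad|(\nabla\Pi_x)e|^2\lesssim\eta^{-1}|e|^2.
\end{equation}
By the second variation formula, the Hessian of $\frac12\delta_i^2$ is
$$|u_{i+1}-/\!/u_i|^2+O(\delta_i^2)(|u_i|^2+|u_{i+1}|^2),$$
and parallel translation satisfies $|/\!/u_i-u_i|\lesssim\delta_i|u_i|$. Also $U$ is a convex function of $\frac12\delta^2$, with derivative $U'(\delta)/\delta\ge\eta^{-1}$. So for tangent vectors $u$
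$$\Hess V(u,u)\ge\tfrac12|\partial u|^2-C(r\tau_*\eta^{-1}+r^2\eta^{-2})|u|^2.$$
Where $\delta_*\le r/2$ we have in addition
\begin{equation}\label{hess}
\Hess V(u,u)\lesssim|\partial u|^2+r^2\eta^{-2}|u|^2,\qquad|(\Hess V-\partial^*\partial)u|\lesssim r\eta^{-2}|u|.
\end{equation}
Since $|\partial\Pi_xe|\lesssim|\partial e|+r\eta^{-1}|e|$, this proves (\ref{converse}).

For compactly supported $w$ the lower bound gives
$$\|\nabla w\|^2+\|\partial w\|^2\lesssim\eta^{-2}[w]^2+r\eta^{-1}\int_B\tau_*|w|^2d\mu_N.$$
By Proposition \ref{pr:hardy} applied to $|w|$, the last term is $\lesssim r^4\eta^{-2}[w]_*^2$ and can be absorbed. Thus
\begin{equation}\label{weighted}
[w]_*^2+\eta r^{-3}\int_B\tau_*|w|^2d\mu_N\lesssim[w]^2.
\end{equation}

Now let $w\in\Dom Q_N$ be arbitrary; it is locally $H^1$ by ellipticity. In this paragraph constants may depend on $N,T$ and $w$. Take cut-offs $\zeta_j$, equal to $1$ for $\tau_*\le2^j$ and to $0$ for $\tau_*\ge2^{j+1}$, with $|\nabla\zeta_j|\le C2^{\theta j}$. Applying (\ref{weighted}) to $\zeta_{j+1}w$ shows that the integral of $|w|^2$ over $\{2^j\le\tau_*\le2^{j+1}\}$ is at most $C2^{(2\theta-1)j}$. So $\|\,|\nabla\zeta_j|\,w\|\to0$, and $\zeta_jw\to w$ in $\Dom Q_N$. Therefore (\ref{weighted}) holds for $w$. As $\tau_*$ is proper, Rellich's theorem gives the compactness.

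Finally (\ref{weighted}) bounds the first two terms of (\ref{garding}). For the third use (\ref{R}), then (\ref{factor}) with $A=J$, and the fact that $\kappa=1$ off $B$. \hfill Q.E.D.

\bigskip

{\bf C.} These finite dimensional complexes have the right cohomology.

\begin{proposition}\label{pr:topology}
For given $\LL$ and $q$, and all large $N$,
$$H^q(\Omega^\cdot_N)\cong H^q(\PP_N;\R)\cong H^q(\LL;\R).$$
\end{proposition}

{\it Proof.} At each boundary point of $\PP_N$ some tangent vector strictly decreases all those $\delta_i$ which equal $r$. Otherwise there would be a non-trivial relation $\sum c_i\nabla\delta_i=0$ among them, with $c_i\ge0$. At each free vertex this forces $c_{i-1}=c_i$ and the absence of a corner. The polygon would then be a geodesic of length $Nr$, which we excluded.

A partition of unity now gives a smooth vector field $X$ near $\overline{\PP}_N$, and $r'<r$, with $X\delta_i<0$ wherever $\delta_i\ge r'$. Its flow $\varphi_t$ satisfies $\delta_i\circ\varphi_t\le\max(\delta_i,r')$. So $V\circ\varphi_t-V$ is bounded above, and $\varphi_t^*$ is uniformly bounded on $\Omega_N^\cdot$ for $0\le t\le1$. By Cartan's formula $\varphi_1^*$ is chain homotopic to the identity, both on $\Omega^\cdot_N$ and on the complex of locally $L^2$ forms. Since $\varphi_1(\PP_N)$ is relatively compact, $\varphi_1^*$ maps the second complex into the first. De Rham's theorem gives the first isomorphism.

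The function $V_0=\sum U(\delta_i)$ is proper on $\PP_N$, and its critical points are geodesics. Choose a regular value $b$ of the energy $\frac12\int|\dot\sigma|^2$, so large that geodesics of greater energy are longer than $(q+2)(\ell+2)$. Such geodesics have index at least $q+2$ for the energy, and also for $V_0$ by the first inequality in (\ref{index}). For large $N$, the set $\{V_0\le b\}$ consists of all polygons of energy at most $b$. It is a deformation retract of the space of $H^1$ paths of energy at most $b$. By Morse theory, in the form allowing degenerate critical points \cite[\S\S16, 17, 22]{Milnor}, its inclusions into $\PP_N$ and into $\LL$ are both $(q+1)$-connected. \hfill Q.E.D.

\section{From polygons back to loops}\label{se:back}

{\bf A.} A function of the points $x_i$ has no gradient in $T_\sigma$, since evaluation at one time is unbounded on $H$. We deal with this by changing the partition. Let $\T$ be either the \emph{coarse} partition, into intervals of length $2\eta$, or a \emph{shifted} partition $\T_s$, $0<s<\eta$. In the free case $\T_s$ consists of all the times $s+j\eta$. In the pinned case it consists of $0$, $T$ and the times $s+j\eta$ with $1\le j\le N-2$. Each interval of $\T$ has exactly one of the times $i\eta$ in its interior. Let $a_{ij}$ be the value at $i\eta$ of the tent function at the $j$-th free time of $\T$.

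Call a vector valued $H^1$ function $g$ on $\PP_N$ \emph{admissible} if it vanishes where $\delta_*\ge r/4$. Extending by zero, we regard it as a function on $\LL$. Define
$$g^\T(y)=\chi^\T(y)\,\E\,g(\Phi^\T(y)),$$
where $\chi^\T$ is a cut-off equal to $1$ when all increments of $y$ are at most $r$, and to $0$ when one exceeds $2r$. By Lemma \ref{le:fill}(iii) this operation is bounded in $L^2(\mu)$.

\begin{lemma}\label{le:transfer}
For admissible $g$,
\begin{gather}
\|g^\T-g\|\lesssim\eta\|\nabla g\|+r\|g\|,\label{tr1}\\
\eta^{-1}\sum_j\Big\|\nabla_jg^\T-\sum_ia_{ij}(\nabla_ig)^\T\Big\|^2\lesssim r^2\|\nabla g\|^2+r^2\eta^{-2}\|g\|^2.\label{tr2}
\end{gather}
\end{lemma}

{\it Proof.} We may take $g$ smooth. For (\ref{tr2}) differentiate under the expectation and use Lemma \ref{le:fill}(ii), (iii). Only boundedly many $i$ contribute for each $j$, and for these $\nabla_ig$ is tangent to $M$ at a point within $Cr$ of $y_j$. The derivative of $\chi^\T$ accounts for the last term.

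For (\ref{tr1}) fix a small $r_0>0$ depending only on $M$. Let $D$ be the event that the increments of $y$ are at most $r$ and that each $x_i$ is within $r_0$ of the preceding $y_j$. By (\ref{close}) for the uniform partition, $\|1_{D^c}g\|\lesssim r\|g\|$.

Given $y$ and $D$, the undetermined $x_i$ are independent. Each has a density proportional to $p_{t'}(y_j,\cdot)p_{t''}(\cdot,y_{j+1})$ on a convex ball, with $t'+t''\le2\eta$. By (\ref{heat}) the Hessian of minus its logarithm is $\gtrsim\eta^{-1}$. So by the Bakry-\'Emery criterion it has Poincar\'e constant $\lesssim\eta$, and the same holds for the product of these laws.

Let $h=\E\{g|y,D\}$, with $h=0$ if an increment of $y$ exceeds $r$. Then $\|1_D(g-h)\|\lesssim\eta\|\nabla g\|$. Also $\|1_{D^c}h\|\lesssim r\|g\|$, by (\ref{close}) for $\T$. Finally Lemma \ref{le:fill}(iii) shows that $g^\T-h$ differs from $\chi^\T\E\{g-h|y\}$ by at most $Cr\|g\|$ in norm. \hfill Q.E.D.

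\begin{lemma}\label{le:coarse}
For $w\in\Dom Q_N$ there is $w'\in\Dom Q_{N/2}$ with $\|\iota w'-\iota w\|+[w']\lesssim[w]$.
\end{lemma}

{\it Proof.} Let $\T$ be the coarse partition and $g=\chi w$. By (\ref{garding}), $\|g-\iota w\|+[g]_*\lesssim[w]$. Define $A:H_N\to H_{N/2}$ by $(Au)_j=u_{2j}$, and put $w'=\Pi_y(\wedge^qA)g^\T$. The form $(\wedge^qA)g$ is fixed by $\Pi_y$, so (\ref{factor}) and (\ref{tr1}) give $\|w'-g\|\lesssim[g]_*$. Moreover $w'$ vanishes if an increment of $y$ exceeds $r/4$. So (\ref{converse}), (\ref{tr2}) and $|\partial Au|\lesssim|\partial u|$ give $[w']\lesssim[g]_*$. \hfill Q.E.D.

\bigskip

{\bf B.} For admissible $g$ put
$$\Ext g=\frac1\eta\int_0^\eta g^{\T_s}ds.$$

\begin{lemma}\label{le:extend}
The components of $\Ext g$ lie in $\Dom\bar d$. Writing $\nabla\Ext g$ for their $H$-valued gradients,
\begin{equation}\label{ex1}
\|\Ext g-g\|+\eta\|\nabla\Ext g\|\lesssim\eta\|\nabla g\|+r\|g\|.
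\end{equation}
If $G$ is admissible with values in the same space as $\nabla g$, and $\partial$ acts on the factor $H_N$ which carries the direction of differentiation, then
\begin{equation}\label{ex2}
\|\nabla\Ext g-G\|\lesssim\|\nabla g-G\|+[G]_*+r\|\nabla g\|+r\eta^{-1}\|g\|.
\end{equation}
\end{lemma}

{\it Proof.} Consider $F(\sigma)=\eta^{-1}\int_0^\eta k(s,\sigma|_{\T_s})ds$ with $k$ smooth, and extend $k$ smoothly to Euclidean arguments. Replacing $\sigma$ by its Fej\'er means gives cylindrical functions. They converge boundedly to $F$, and their gradients converge boundedly in $H$. So $F\in\Dom\bar d$. Its gradient is $\eta^{-1}\nabla_jk(s,\cdot)$ at each free time $s+j\eta$ of $\T_s$, and is zero at times not of this form. By closedness the same holds when $k$ is $L^2$ in $s$ with values in $H^1$, and so for $\Ext g$.

Now (\ref{ex1}) follows from Lemma \ref{le:transfer}. For (\ref{ex2}) write
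$$\|\nabla\Ext g-G\|^2=\int_0^\eta\sum_j\|\eta^{-1}\nabla_jg^{\T_s}-G_j\|^2ds.$$
In the pinned case $\nabla_j$ and $a_{ij}$ are read as zero for $j=0,N-1$. We have
$$\eta\sum_j\Big|\sum_ia_{ij}G_i-G_j\Big|^2\lesssim\eta^2|\partial G|^2.$$
Indeed, away from the ends $\sum_ia_{ij}G_i$ is a convex combination of $G_j$ and $G_{j+1}$, while near the ends we use $G_0=G_N=0$. Combine this with (\ref{tr2}) for $g$ and (\ref{tr1}) for $G$. \hfill Q.E.D.

\bigskip

\underline{Remark:} Lemmas \ref{le:fill}, \ref{le:transfer} and \ref{le:extend} use only the Markov property and estimates on single intervals. They hold, with the same proofs, for paths pinned at several of the times $i\eta$ at least four steps apart. One takes the pinned shifted partition between consecutive pins. This will be used in \S\ref{se:weyl}.

\bigskip

{\bf C.} Put $\lambda=r^{1/3}$. Let $S=S_N$ be the spectral projection of $\Delta_N$ for $[0,\lambda^2\eta^{-2}]$. It has finite rank in each degree, and $[z]\lesssim\lambda\|z\|$ on its image. The basic approximation result is the following. Its point is that the error in $dz$ is much smaller than $\lambda\eta^{-1}\|z\|$.

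\begin{theorem}\label{th:extension}
For $z\in\Image S$ there is $z'\in\Dom\bar d$ with
$$\|z'-\iota z\|\lesssim\lambda\|z\|,\qquad\|\bar dz'-\iota\,dz\|\lesssim\lambda^{3/2}\eta^{-1}\|z\|.$$
\end{theorem}

{\it Proof.} Suppose $\|z\|=1$ and put $v=\chi z$. By (\ref{garding}) for $z$ and $dz$,
\begin{equation}\label{cut}
[v]_*\lesssim\lambda,\qquad\|v-\iota z\|+\eta\|dv-\iota\,dz\|\lesssim r.
\end{equation}
Apply the spectral projection of the \emph{scalar} operator $\Delta_N^0$ for $[0,\lambda\eta^{-2}]$ to each component of $v$. This writes $v=f+h$, with $f$ the projected part. We claim that
\begin{equation}\label{high}
\|\nabla h\|\lesssim\lambda^{3/2}\eta^{-1},\qquad\|h\|\lesssim\lambda.
\end{equation}

Let $\chi'$ be a cut-off equal to $1$ for $\delta_*\le r/8$ and to $0$ for $\delta_*\ge r/4$, and put $u=\chi'\Pi_xh$. By (\ref{converse}), $Q_N(u)\lesssim\eta^{-2}$. By (\ref{weitz}), (\ref{curv}) and (\ref{hess}),
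\begin{align*}
Q_N(v,u)&=\la\nabla v,\nabla h\ra+\la\partial v,\partial h\ra+O(r\eta^{-2})\\
&=\|\nabla h\|^2+\|\partial h\|^2+O(r\eta^{-2}),
\end{align*}
because the constant matrix $\partial$ commutes with the scalar spectral projection. On the other hand, moving $\chi$ from one argument of $Q_N$ to the other costs at most $C\eta^{-1}\sup|\nabla\chi|$. So
$$Q_N(v,u)=\la\Delta_Nz,\chi u\ra+O(r\eta^{-2})\le\lambda^2\eta^{-2}\|h\|+O(r\eta^{-2}).$$
Since $\|h\|\le\eta\lambda^{-1/2}\|\nabla h\|$ and $r=\lambda^3$, we obtain (\ref{high}).

Now take $g=\chi'f$ and $G=\chi'\nabla f$. The differential of each component of $f$ lies in the spectral subspace of $\Delta^1_N$ for $[0,\lambda\eta^{-2}]$. So (\ref{garding}) for one forms gives
$$[G]_*\lesssim\lambda^{1/2}\|\nabla f\|\lesssim\lambda^{3/2}\eta^{-1}.$$
Also $v-g=\chi'h$, $\nabla v-G=\chi'\nabla h$ and $\|\nabla g-G\|\lesssim r\eta^{-1}$. By Lemma \ref{le:extend} and (\ref{high}),
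$$\|\Ext g-v\|\lesssim\lambda,\qquad\|\nabla\Ext g-\nabla v\|\lesssim\lambda^{3/2}\eta^{-1}.$$

Put $z'=\Pi\,\Ext g$. For $e\in H$ we have $\Pi e=\bar d\la\sigma,e\ra$. It follows by approximation that $z'\in\Dom\bar d$ and $\bar dz'=\Pi\operatorname{Alt}\nabla\Ext g$, where $\operatorname{Alt}:H\otimes\wedge^qH\to\wedge^{q+1}H$ is exterior multiplication. Likewise $v=\Pi_xv$ and $dv=\Pi_x\operatorname{Alt}\nabla v$. By (\ref{close}), $\|(\Pi-\Pi_x)k\|\lesssim r\|k\|$ for $k=v$ and for $k=\operatorname{Alt}\nabla v$. With (\ref{cut}) this completes the proof. \hfill Q.E.D.

\section{Discreteness of the spectrum and the Hodge theorem}\label{se:hodge}

{\bf A.} From now on we suppress $\iota$, and regard $S_N$ as an orthogonal projection in $\A^q$.

\begin{theorem}\label{th:compact}
Assume (C). For $\phi\in\Dom Q$,
\begin{equation}\label{approx}
\|\phi-S_N\phi\|^2\lesssim\lambda^{1/2}\|\phi\|^2+\eta\lambda^{-1}\|\phi\|\,Q(\phi)^{1/2}.
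\end{equation}
Consequently every $\Delta^q$ has compact resolvent, and for some $c>0$
\begin{equation}\label{count}
\N_q(c\lambda^2\eta^{-2})\le\rank S_N.
\end{equation}
\end{theorem}

{\it Proof.} Let $w=S_N\phi$. With $z=d^*w$, Theorem \ref{th:extension} gives
$$\|z\|^2=\la\phi,dz\ra=\la d^*\phi,z'\ra+O(\lambda^{3/2}\eta^{-1})\|\phi\|\|z\|.$$
With $z=dw$, the bound on $R^*$ in (\ref{garding}), applied to $d^*z$, gives
$$\|z\|^2=\la\phi,d^*z\ra=\la R\,\bar d\phi,z\ra+O(\lambda^2\eta^{-1})\|\phi\|\|z\|.$$
Hence $[S_N\phi]\lesssim\lambda\epsilon_N$, where
$$\epsilon_N=\lambda^{1/2}\|\phi\|+\eta\lambda^{-1}Q(\phi)^{1/2}.$$

By the spectral theorem $\|(1-S_N)w'\|\le[w']/\lambda$ for every $w'\in\Dom Q_N$. So Lemma \ref{le:coarse}, applied to $S_{2N}\phi$, shows that $\|(1-S_N)S_{2N}\phi\|\lesssim\epsilon_N$. Therefore
$$\|S_{2N}\phi\|^2=\la\phi,S_{2N}\phi\ra\le\|S_N\phi\|\|S_{2N}\phi\|+C\epsilon_N\|\phi\|,$$
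and so
\begin{equation}\label{step}
\|S_{2N}\phi\|^2\le\|S_N\phi\|^2+C\epsilon_N\|\phi\|.
\end{equation}
For the forms in (\ref{test}), (\ref{converse}) gives $[e_N]=O(r)$, with a constant depending on $e$. Thus $(1-S_N)e_N\to0$, and $S_N\to1$ strongly on $\Omega^q$. The numbers $\epsilon_N$ decay geometrically along $N,2N,4N,\dots$, so summing (\ref{step}) proves (\ref{approx}).

By (\ref{approx}) the inclusion of $\Dom Q$ in $\A^q$ is a norm limit of operators of finite rank. It also shows that $S_N$ is injective on the spectral subspace of $\Delta^q$ for $[0,c\lambda^2\eta^{-2}]$. \hfill Q.E.D.

\bigskip

{\bf B.} To identify the kernel we use the mapping cone of $R$. Put $\nu=\lambda^{5/4}\eta^{-1}$ and $\varepsilon=\lambda^{1/8}$. The spaces $\Omega^q\oplus\Omega_N^{q-1}$ form a Hilbert complex with
$${\bf d}(\phi,w)=(\bar d\phi,\ \nu R\phi-dw),\qquad{\bf d}^*(\phi,w)=(d^*\phi+\nu R^*w,\ -d^*w).$$

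\begin{lemma}\label{le:cone}
On $\Dom{\bf d}\cap\Dom{\bf d}^*$ we have $\|{\bf d}k\|^2+\|{\bf d}^*k\|^2\ge(1-C\varepsilon)\nu^2\|k\|^2$.
\end{lemma}

{\it Proof.} For $k=(\phi,w)$ put $a^2=Q(\phi)+\nu^2\|\phi\|^2$ and $b^2=Q_N(w)+\nu^2\|w\|^2$. The left hand side equals
$$Q(\phi)+\nu^2\|R\phi\|^2+Q_N(w)+\nu^2\|R^*w\|^2+2\nu X(w),$$
where $X(w)=\la d^*\phi,R^*w\ra-\la R\phi,dw\ra$.

By (\ref{garding}) we have $\nu\|R^*w-w\|\lesssim\varepsilon b$, and also $\|SR\phi-S\phi\|\lesssim\lambda\|\phi\|$. By (\ref{approx}), $\nu\|\phi-S\phi\|\lesssim\varepsilon a$. Hence
$$\nu^2\|SR\phi\|^2\ge\nu^2\|\phi\|^2-C\varepsilon^2a^2.$$
So the first four terms add up to at least $(1-C\varepsilon)(a^2+b^2)$. Since $\|R\|\le1+Cr$, we also get $\nu\|(1-S)R\phi\|\lesssim\varepsilon a$.

It remains to show that $\nu|X(w)|\lesssim\varepsilon ab$. Write $w=z+w_1$ with $z=Sw$. Then $\|w_1\|\le\eta\lambda^{-1}b$, and $dw_1$ is orthogonal to $\Image S$. So
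$$\nu|X(w_1)|\lesssim\nu\eta\lambda^{-1}ab+\nu\|(1-S)R\phi\|\,b\lesssim\varepsilon ab.$$
With $z'$ as in Theorem \ref{th:extension},
$$X(z)=\la d^*\phi,R^*z-z'\ra+\la\phi,\bar dz'-R^*dz\ra.$$
Hence $\nu|X(z)|\lesssim(\lambda+\lambda^{3/2}\eta^{-1}\nu^{-1})ab\lesssim\varepsilon ab$. \hfill Q.E.D.

\begin{theorem}\label{th:hodge}
Assume (C). For every $q$ there is an orthogonal decomposition into closed subspaces
$$\Omega^q=\Ker\Delta^q\oplus\Image\bar d\oplus\Image d^*.$$
For large $N$ the pull back $R_N$ induces an isomorphism
$$\Ker\Delta^q\cong\frac{\Ker\bar d}{\Image\bar d}\longrightarrow H^q(\LL;\R).$$
\end{theorem}

{\it Proof.} The decomposition follows from Theorem \ref{th:compact}. By Lemma \ref{le:cone} the Laplacian of the cone is invertible in degrees $q$ and $q+1$, so the cone is exact there. The long exact sequence shows that $R$ induces an isomorphism $H^q(\Omega^\cdot)\to H^q(\Omega^\cdot_N)$. Now apply Proposition \ref{pr:topology}. \hfill Q.E.D.

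\bigskip

{\bf C.} The same lemma compares the rest of the spectra. Let $\N^N_q(E)$ be the number of eigenvalues of $\Delta_N^q$ in $[0,E]$.

\begin{theorem}\label{th:limit}
Assume (C). For $0\le E\le r\eta^{-2}$,
$$\N^N_q(E)\le\N_q((1+C\varepsilon)E),\qquad\N_q(E)\le\N_q^N((1+C\varepsilon)E).$$
In particular the $j$-th eigenvalue of $\Delta_N^q$ tends to that of $\Delta^q$, for each $j$.
\end{theorem}

{\it Proof.} The kernels have the same dimension. In either complex the spectrum on coexact $p$-forms equals that on exact $(p+1)$-forms. So it is enough to prove the first inequality for exact forms and the second for coexact forms, in each degree.

Let $w$ be an exact form in the spectral subspace of $\Delta_N$ for $[0,E]$. Then ${\bf d}(0,w)=0$. By Lemma \ref{le:cone} we can write
$$w=R\psi-d\alpha,\qquad\bar d\psi=0,\qquad\|\psi\|^2+\nu^2\|\alpha\|^2\le(1+C\varepsilon)\|w\|^2.$$
Here $\psi$ is exact, because $R$ is injective on cohomology. Now $\|w\|^2=\la\psi,R^*w\ra-\la\alpha,d^*w\ra$ and $\sqrt E\le\varepsilon\nu$. So the exact part of $R^*w$ has norm at least $(1-C\varepsilon)\|w\|$. Its image under $d^*$ is $R^*d^*w$, which has norm at most $(1+Cr)\sqrt E\|w\|$. The min-max principle gives the first inequality.

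Dually, let $\phi$ be a coexact form in the spectral subspace of $\Delta$ for $[0,E]$. Since ${\bf d}^*(\phi,0)=0$ we can write $\phi=R^*v+d^*\alpha$, with $d^*v=0$ and $\|v\|^2+\nu^2\|\alpha\|^2\le(1+C\varepsilon)\|\phi\|^2$. Here $v$ is coexact, because $R$ is surjective on cohomology. As before the coexact part of $R\phi$ has norm at least $(1-C\varepsilon)\|\phi\|$, and its differential is $R\,\bar d\phi$. \hfill Q.E.D.

\section{The Weyl law}\label{se:weyl}

For paths pinned in $\R^n$ the eigenvalues are proportional to sums of squares of integers. Counting partitions into squares then gives the exponent $1/3$. The same exponent holds under (C).

\begin{theorem}\label{th:weyl}
Assume (C). For every $q$,
$$\lim_{E\to\infty}\frac{\log\log\N_q(E)}{\log E}=\frac13.$$
In particular $e^{-t\Delta^q}$ is of trace class for every $t>0$.
\end{theorem}

{\bf A.} \underline{A first bound, uniform in $T$.} Cut $M$ into $O(\eta^{-3n})$ cells, each uniformly bi-Lipschitz to a cube of side $\eta^3$. Select any set of free vertices. For $w\in\Image S_N$ let $g=\chi w$, and let $\bar g$ be obtained from $g$ by averaging each selected variable over its cell, with respect to volume. Near the support of $g$, moving these variables within their cells changes $V$ by $O(1)$. The Poincar\'e inequality on products of cells gives $\|g-\bar g\|^2\lesssim\eta^7\|\nabla g\|^2$. So by (\ref{garding}) and Jensen's inequality
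\begin{equation}\label{cells}
\|\bar g\|\ge\tfrac12\|w\|,\qquad\|\nabla'\bar g\|\lesssim\lambda\eta^{-1}\|w\|,
\end{equation}
where $\nabla'$ is the gradient in the unselected variables.

Selecting all the vertices gives $\rank S_N\le\eta^{-CN}$. In (\ref{count}) take $N$ comparable with a large multiple of $(1+E)^{3/5}$. This gives $\log\N_0(E/T^2)\lesssim(1+E)^{2/3}\log(2/T)$, and so
\begin{equation}\label{trace}
\tr e^{-T^2\Delta^0}=\int_0^\infty e^{-E}\N_0(E/T^2)\,dE\le\exp\big(C\log^3(2/T)\big).
\end{equation}
This holds for all pinned spaces with $T\le1$, whatever their end points.

\bigskip

{\bf B.} \underline{The upper bound.} By scaling, let our space $\LL$ have $T=1$. Let $K$ be a power of $2$ comparable with $N^{2/3}$, and select the free vertices at the times $j/K$. There are at most $N^{CK}$ products of cells $c$; fix a point in each. The paths through this point form a product $\LL_c$ of $K$ pinned spaces of duration $1/K$. On it $\bar g$ restricts to an admissible function $\bar g_c$.

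Since $V$ varies by $O(1)$ over cells, there are weights $\pi_c>0$, independent of $w$, such that $\|\bar g\|^2$ and $\|\nabla'\bar g\|^2$ are comparable with $\sum\pi_c\|\bar g_c\|^2$ and $\sum\pi_c\|\nabla\bar g_c\|^2$. Using the Remark in \S\ref{se:back}B, put $F_c=\Ext\bar g_c$. By (\ref{ex1}) and (\ref{cells}),
$$\sum\pi_c\|F_c\|^2\gtrsim\|w\|^2,\qquad\sum\pi_c\|\nabla F_c\|^2\lesssim N^2\|w\|^2.$$

The scalar Laplacian $\Delta_c$ of $\LL_c$ is the sum of those of its $K$ factors, and $\dim\wedge^qH_N\le(mN)^q$. By the min-max principle and (\ref{trace}),
$$\rank S_N\le(mN)^q\sum_ce^{CN^2/K^2}\tr e^{-\Delta_c/K^2}\le\exp\big(CN^{2/3}\log^3N\big).$$
With (\ref{count}) this gives $\log\N_q(E)\le E^{1/3+O(\theta)}$ for large $E$.

\bigskip

{\bf C.} \underline{The lower bound.} Keep $T=1$. Now let $K$ be a power of $2$ comparable with $N^{2/3-C_1\theta}$, where $C_1$ is a large absolute constant, and put $\rho=K^{-1/2-\theta}$. Regard $\PP_N$ as a subset of $H_N$, using the free vertices as coordinates.

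Every ball of radius $5\rho$ in $H_N$ has $\mu_N$-measure at most $e^{-K}$. To see this let $u$ be its centre. If $x$ is in the ball, then some residue class of indices modulo $N/K$ contains at least $K/2$ free vertices with $|x_i-u_i|\le8\rho$. Since $p_t\lesssim t^{-n/2}$, this event has probability at most
$$CN^{1+n/2}\,2^K\,(CK^{n/2}\rho^n)^{K/2-1}\le e^{-K}.$$

On the other hand, a fixed ball in the H\"older space of exponent $\frac12-\theta$ has $\mu$-measure at least $\frac34$, and $\kappa=1$ on it for large $N$. By the usual covering estimate for H\"older balls, a set of $\mu_N$-measure $\frac34$ is therefore covered by at most $e^L$ balls of radius $\rho$, with $L=K^{1+O(\theta)}$. Those of measure at least $e^{-L}/4$ cover measure at least $\frac12$. Among their centres take a maximal family with mutual distances greater than $4\rho$. By the previous paragraph it has at least $e^K/2$ members.

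For each member $u$ put
$$f(x)=\big(\exp\{L(2-|x-u|/\rho)\}-1\big)_+.$$
These functions have disjoint supports. They satisfy $\|f\|\ge1$ and $|\nabla f|\le L\rho^{-1}(f+1)$. Hence
$$\|\nabla f\|\le2L\rho^{-1}\|f\|\le rN\|f\|,$$
by the choice of $C_1$. By (\ref{garding}), $\|\chi f\|\ge\frac12\|f\|$.

Fix non-zero smooth functions $\psi_1,\dots,\psi_q$ with disjoint compact supports in $(0,1)$. Let $e$ range over the $q$-vectors $\psi_1^Nb_1\wedge\dots\wedge\psi_q^Nb_q$, with the $b_j$ in the standard basis of $\R^m$. Then $\sum_e|\Pi_xe|^2=n^q\prod_j|\psi_j^N|^2\gtrsim1$. So for each $f$ we can choose $e$ such that $w=\chi f\,\Pi_xe$ has $\|w\|\gtrsim\|f\|$. By (\ref{converse}), $Q_N(w)\lesssim r^2N^2\|w\|^2$. These forms have disjoint supports, so Theorem \ref{th:limit} gives
$$\N_q(Cr^2N^2)\ge e^K/2.$$
Thus $\log\N_q(E)\ge E^{1/3-O(\theta)}$ for large $E$. The operator $\Delta^q$ does not depend on $\theta$, which can be taken arbitrarily small. Together with \S\ref{se:weyl}B this proves Theorem \ref{th:weyl}. \hfill Q.E.D.

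\end{document}
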